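\documentclass[11pt, a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{microtype}
\usepackage{tikz}
\usepackage[font=small, labelfont=bf, skip=8pt]{caption}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\tikzset{vx/.style={circle, draw, fill=white, inner sep=1.6pt}}

\title{Even factors in edge-chromatic critical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a connected graph with maximum degree $k$. We call $G$ \textit{$k$-critical} if it is not $k$-edge-colourable, but becomes so when any edge is removed. An \textit{even factor} of $G$ is a spanning subgraph whose degrees are all even and positive. Bej and Steffen conjectured that every critical graph has an even factor \cite{BS}, and Steffen and Wolf confirmed this when at most $2k-6$ vertices have degree two \cite{SW}. In this paper, we decide the conjecture for every $k$: it is true for $k \geq 4$ and false for $k=3$. For $k=3$ it coincides with Vizing's 2-factor conjecture, and we exhibit a $3$-critical graph on $131$ vertices with no 2-factor. The proof for $k\geq 4$ uses sequences of Kempe chains which resemble Allie's \textit{meta-Kempe chains} \cite{Allie2026}, but switch colours only at vertices of small degree in a cut.
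\end{abstract}

\section{Introduction}

\textit{Critical graphs} are the minimal obstructions to colouring the edges of a graph with as many colours as its maximum degree. Precisely, a connected graph $G$ with maximum degree $k$ is \textit{$k$-critical} if $G$ is not $k$-edge-colourable and $G-e$ is $k$-edge-colourable for every edge $e$. Every snark, for instance, contains a $3$-critical subgraph. The $2$-critical graphs are the odd cycles, so only $k \geq 3$ is of interest. Adjacency lemmas say a great deal about critical graphs locally, but much less is known about their spanning subgraphs.

An \textit{even factor} of $G$ is a spanning subgraph in which every degree is even and positive. A \textit{2-factor} is an even factor in which every degree is two. Vizing proposed the first of the following statements in 1965. In their survey on factors of critical graphs, Bej and Steffen proposed the second as a relaxation of it.

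\begin{conjecture}\label{con_vizing} \cite{Vizing}
Let $G$ be a $k$-critical graph. Then $G$ has a 2-factor.
\end{conjecture}

\begin{conjecture}\label{con_even} \cite{BS}
Let $G$ be a $k$-critical graph. Then $G$ has an even factor.
\end{conjecture}

Conjecture \ref{con_vizing} holds for overfull graphs \cite{GS} and for graphs of order $n$ with $k \geq n/2$ \cite{ChenShan}. Very recently, it was proved for large $n$ and $k \geq 2\lfloor (n-1)/8\rfloor$ \cite{CFS}. A companion conjecture of Bej and Steffen, on path factors, was proved in \cite{KS}. As for Conjecture \ref{con_even}, every bridgeless graph with minimum degree at least three has an even factor \cite{Fleischner}. The difficulty therefore lies with the vertices of degree two, which we call \textit{divalent}. The best result we know of is due to Steffen and Wolf, who proved the conjecture for graphs with at most $2k-6$ divalent vertices \cite{SW}. They show that a counterexample has an edge cut in which all but at most two edges meet divalent vertices. By following Kempe chains across this cut, they then show that the cut is large. We start from the same cut and show that, for $k \geq 4$, it cannot exist at all.

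Our tool resembles one in Allie's proof that the weak oddness of a snark is less than twice its resistance \cite{Allie2026}. Allie joins Kempe chains in different pairs of colours end to end, calls the result a \textit{meta-Kempe chain}, and swaps colours along all of it. In his setting, each switch between pairs and each retained intersection of chains may cost an odd component. We use one kind of chain on each side of the cut and switch only at the cut. Chains then share no edges, and the switching vertices have colours to spare, so the swap costs nothing. An averaging argument deals with the one edge of the cut at which we cannot switch. This proves Conjecture \ref{con_even} for all $k \geq 4$ (Theorem \ref{thm_even}).

The method needs four colours, and so does the conjecture. For $k=3$, where the two conjectures are the same statement, we construct a counterexample on $131$ vertices. We also construct infinitely many in which every set of disjoint cycles misses a fixed proportion of the vertices (Theorem \ref{thm_three}). The building block is the fragment of the Petersen graph familiar from the work of Loupekine \cite{Isaacs}, Goldberg \cite{Goldberg} and Holyer \cite{Holyer}. The idea of using Petersen fragments to force the route of a 2-factor appears in \cite{Allie2019}.

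\section{Preliminaries}

All graphs are finite and simple. A \textit{$k$-colouring} is a proper edge-colouring from a set of $k$ colours. Critical graphs are bridgeless, and so have minimum degree at least two. A spanning subgraph with all degrees even, zero being allowed, is a \textit{spanning even subgraph}. (This is what is called an even factor in \cite{Allie2026}. We follow the terminology of \cite{BS,SW}.) A \textit{Kempe chain} is a component of the subgraph formed by the edges of two given colours. To \textit{swap} it is to interchange those colours on it.

Let $L$ and $R$ be graphs without isolated vertices. We call $(L,R)$ a \textit{light pair} if the following hold:
\begin{itemize}
\item $L$ and $R$ have exactly one common edge $e$. One end of $e$ has degree one in $L$, and the other has degree one in $R$.
\item Every other common vertex has degree one in both $L$ and $R$, except that at most one of them, always denoted $y$, has degree one in $L$ and degree two in $R$.
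\end{itemize}
The set of these other common vertices is denoted $Z$. A \textit{junction} at $z \in Z$ consists of the edge of $L$ at $z$ and an edge of $R$ at $z$. Thus there are two junctions at $y$ and one at every other vertex of $Z$. Colourings of $L$ and $R$ combine to a colouring of $L \cup R$ exactly when they agree on $e$ and no junction is monochromatic. We say that $z \in Z$ is \textit{$k$-tied} if the colour of $e$ appears at $z$ in every $k$-colouring of $L$ and in every $k$-colouring of $R$.

When there are four colours, we take them to be $(\pm1,\pm1)$ and write a colouring as $f=(f_1,f_2)$. Let $\cF$ and $\cG$ be the sets of $4$-colourings of $L$ and of $R$, respectively, in which $e$ is coloured $(1,1)$. Both sets are invariant under permutations of the other three colours. Given $f \in \cF$ and $g \in \cG$, we use the following terms.
\begin{itemize}
\item A \textit{left chain} is a Kempe chain of $f$ whose two colours have the same first coordinate. A \textit{right chain} is a Kempe chain of $g$ whose two colours have the same second coordinate. The left chains partition $E(L)$ and the right chains partition $E(R)$. Swapping a left chain negates $f_2$ on it, and swapping a right chain negates $g_1$ on it. Neither swap changes the partitions.
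\item $P$ and $Q$ are the left and right chains containing $e$. Each is a path whose first edge is $e$. Their last vertices are $p=p(f)$ and $q=q(g)$, respectively. All other left and right chains are \textit{free}.
\item A junction lies on one left chain and one right chain. The left chain \textit{clears} it if the colours of its two edges differ in the second coordinate. The right chain \textit{clears} it if they differ in the first coordinate.
\item $P$ is \textit{blocked} if some junction at $p$ lies on $P$ and is not cleared by $P$. Likewise for $Q$ and $q$.
\end{itemize}
Swapping a chain reverses, for each junction on it, whether it clears that junction. It has no effect on what any other chain clears. A \textit{meta-Kempe chain} is an alternating sequence of left and right chains in which consecutive chains meet in a junction. See Figure \ref{fig_meta}.

\begin{figure}[ht]
\centering
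\begin{tikzpicture}[font=\small, line width=0.7pt]
\draw[rounded corners, gray] (-4,-3.9) rectangle (-0.9,0.9);
\draw[rounded corners, gray] (0.9,-3.9) rectangle (4,0.9);
\node at (-3.6,-3.5) {$L$};
\node at (3.6,-3.5) {$R$};
\draw (-1.2,0) -- node[above] {$e$} (1.2,0);
\foreach \j in {-0.8,-1.6,-2.4} {
  \draw (-1.2,\j) -- (1.2,\j);
  \node[vx] at (0,\j) {};
}
\node[above=2pt] at (0,-0.8) {$p$};
\draw (-1.2,-3.2) -- (0,-3.2) -- (1.2,-2.95);
\draw (0,-3.2) -- (1.2,-3.45);
\node[vx, label=below:$y$] at (0,-3.2) {};
\draw[dashed] (-1.2,0) .. controls (-3,0) and (-3,-0.8) .. (-1.2,-0.8);
\node at (-2.9,-0.4) {$P$};
\draw[dashed] (1.2,0) .. controls (2,0) and (2,0.4) .. (3,0.4);
\node[vx, label=right:$q$] at (3,0.4) {};
\node at (1.7,0.45) {$Q$};
\draw[dashed, line width=1.6pt] (1.2,-0.8) .. controls (3,-0.8) and (3,-1.6) .. (1.2,-1.6);
\draw[dashed, line width=1.6pt] (-1.2,-1.6) .. controls (-3,-1.6) and (-3,-2.4) .. (-1.2,-2.4);
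\draw[dashed, line width=1.6pt] (1.2,-2.4) -- (3,-2.4);
\node[vx] at (3,-2.4) {};
\end{tikzpicture}
\caption{A light pair, with $Z$ in the middle. The three thick free chains form a meta-Kempe chain. Going along it from $p$, each of them can be set to clear the junction at which it begins.}
\label{fig_meta}
\end{figure}

We need two known results. The first refines a criterion for even factors found in \cite[Theorem 6.2]{AK}. The second is a special case of the Haj\'os join; see also \cite{LeChenShan}.

\begin{lemma}\label{lem_barrier} \cite[Theorem 5]{SW}
Let $G$ be a connected graph with minimum degree at least two and no even factor. Then there is an independent set $X \subset V(G)$ such that the following statements hold:
\begin{enumerate}
\item[(i)] Each vertex of $X$ has at most one neighbour in each component of $G-X$.
\item[(ii)] Each component of $G-X$ is joined to $X$ by an odd number of edges.
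\item[(iii)] $G-X$ has more than $\sum_{v \in X}(d(v)-2)$ components.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem_hajos} \cite[Theorem 6]{Jakobsen}
Let $G$ and $H$ be disjoint $3$-critical graphs. Let $v$ be a divalent vertex of $G$ with neighbours $v_1,v_2$, and let $u_1u_2$ be an edge of $H$. Then the graph obtained from $G-v$ and $H-u_1u_2$ by adding the edges $u_1v_1$ and $u_2v_2$ is $3$-critical.
\end{lemma}

We call this operation \textit{inserting $H-u_1u_2$ at $v$}. It preserves the degree of every vertex other than $v$.

\section{Main results}

\begin{lemma}\label{lem_meta}
Let $(L,R)$ be a light pair such that $L \cup R$ is not $4$-colourable. Let $f \in \cF$ and $g \in \cG$. Then the following statements hold:
\begin{enumerate}
\item[(i)] If $p=y$, then $P$ is blocked. If $q=y$, then $Q$ is blocked.
\item[(ii)] At least one of $P$ and $Q$ is blocked.
\item[(iii)] Suppose that $p,q \in W \subseteq Z \setminus \{y\}$, and that every free chain with an end in $W$ has both ends in $W$. Then both $P$ and $Q$ are blocked.
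\end{enumerate}
\end{lemma}

\begin{proof}
Call $y$ \textit{split} if the colours of its two edges in $R$ have different second coordinates. These edges then lie on two different right chains, both ending at $y$. If $y$ is not split, then one right chain passes through $y$, and the left chain at $y$ clears both junctions there or neither. In that case we regard the two as a single junction which lies on the left chain only. With this convention, chains have junctions only at their ends.

Call a junction \textit{open} if it is cleared by neither $P$ nor $Q$. Suppose we could assign to each open junction a free chain on which it lies, using no chain twice. Swapping those chains which do not yet clear their assigned junctions would leave every junction cleared and $e$ unchanged. This would colour $L \cup R$, so no such assignment exists.

Suppose that every open junction lies on a free chain. Form a multigraph $M$ whose vertices are the free chains. An open junction on two free chains is an edge of $M$, and an open junction on just one is a half-edge. The paths of $M$ are meta-Kempe chains. Every vertex of $M$ has degree at most two, except that the left chain at a split $y$ may have degree three. By a \textit{defect} we mean a half-edge or a vertex of degree three.

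Consider a component of $M$ with at most one defect, with $n$ vertices, and with $m$ edges and half-edges in total. Counting degrees gives $2m \leq 2n+1$. So the component consists of a spanning tree and at most one further edge or half-edge. Root the tree at an end of this further one, if it exists, and assign it to the root. Assign each tree edge to its end farther from the root. This cannot be possible in every component, so we have shown:
\begin{equation}\label{eq_star}
\text{some open junction lies on no free chain, or some component of $M$ has two defects.}
\end{equation}

(i) Suppose that $p=y$ and $P$ is not blocked. Then no junction at $y$ is open. Every open junction lies on a free left chain, and at most one lies on $Q$. So $M$ has at most one defect, contrary to \eqref{eq_star}. Suppose that $q=y$ and $Q$ is not blocked. Then $y$ is split and at most one junction at $y$ is open. Every open junction lies on a free right chain, and at most one lies on $P$. Again $M$ has at most one defect.

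(ii) By (i), we may assume that $p \neq y$ and $q \neq y$. If neither chain is blocked, then no open junction lies on $P$ or $Q$. The only possible defect is at the left chain ending at $y$. It is a vertex of degree three if $y$ is split, and a half-edge otherwise. This contradicts \eqref{eq_star}.

(iii) Suppose that one of $P$ and $Q$ is not blocked. Then at most one open junction lies on $P$ or $Q$, and none does if $p=q$. Such a junction is a half-edge in a component of $M$ all of whose chains have both ends in $W$. The only other possible defect is at the left chain ending at $y$, which is in a different component. This contradicts \eqref{eq_star}.
\end{proof}

Lemma \ref{lem_meta} says that $P$ or $Q$ is blocked for every choice of the two colourings. We now show that, on average, this leaves room for only one kind of obstruction.

\begin{lemma}\label{lem_four}
Let $(L,R)$ be a light pair such that $L$ and $R$ are $4$-colourable but $L \cup R$ is not. Then some vertex of $Z$ is $4$-tied.
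\end{lemma}

\begin{proof}
Suppose first that $p=y$ for some $f \in \cF$. The edge of $L$ at $y$ is then coloured $(1,-1)$ or $(1,1)$. Recall that in any $g \in \cG$ we may permute the colours other than $(1,1)$.
\begin{itemize}
\item Let the edge be coloured $(1,-1)$. If some $g$ has $(1,1)$ at $y$, arrange that its other colour at $y$ is $(-1,1)$. Then $P$ is not blocked. If no $g$ has $(1,1)$ at $y$, take one with $(-1,1)$ and $(1,-1)$ at $y$. The right chain ending in the first of these edges is not free, since swapping it would bring $(1,1)$ to $y$. So $q=y$ and $Q$ is not blocked. Both outcomes contradict Lemma \ref{lem_meta}(i).
\item Let the edge be coloured $(1,1)$. Every $g$ has $(1,1)$ at $y$, since otherwise we could arrange for $(1,-1)$ and $(-1,-1)$ at $y$, and $P$ would not be blocked. Take $g$ with $(1,1)$ and $(1,-1)$ at $y$. The right chain ending in the first of these edges is not free, since swapping it would remove $(1,1)$ from $y$. So $q=y$. By Lemma \ref{lem_meta}(i), $Q$ is blocked for every member of $\cF$. The colour of the edge of $L$ at $y$ therefore always has first coordinate $1$. Interchanging coordinates, it always has second coordinate $1$ as well. Thus $y$ is $4$-tied.
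\end{itemize}
From now on we may assume that $p \neq y$ for every $f \in \cF$.

Choose $f \in \cF$ and $g \in \cG$ independently and uniformly at random. For $z \in Z$, let $f_i(z)$ be the value of $f_i$ on the edge of $L$ at $z$, and let $g_i(z)$ be the sum of the values of $g_i$ on the edges of $R$ at $z$. Let $s$ be the value of $f_2$ on the last edge of $P$, and let $t$ be the value of $g_1$ on the last edge of $Q$. We claim that
\begin{equation}\label{eq_mean}
\E f_1(z)=\E f_2(z)=\E[s\one_{p=z}], \qquad \E g_2(z)=\E g_1(z)=\E[t\one_{q=z}].
\end{equation}
In each case the first equality follows by interchanging coordinates. Swapping the left chain at $z$ is an involution on the colourings with $p \neq z$, and it negates $f_2(z)$. These colourings therefore contribute nothing to $\E f_2(z)$. In the same way, an edge of $R$ at $z$ contributes to $\E g_1(z)$ only when it lies on $Q$. If $Q$ passes through $z$, then the two contributions cancel. This proves \eqref{eq_mean}.

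Define
$$A=\sum_{z \in Z} s\one_{p=z}\,g_2(z), \qquad B=\sum_{z \in Z} t\one_{q=z}\,f_1(z), \qquad C=\sum_{z \in Z} s\one_{p=z}\,t\one_{q=z}.$$
By \eqref{eq_mean} and independence, $\E A=\E B=\E C$. All three take values in $\{-1,0,1\}$. Moreover, $A=1$ exactly when $P$ is blocked, and $B=1$ exactly when $Q$ is blocked.

If $p=q \in Z$, then $A=B=1$ by Lemma \ref{lem_meta}(iii) with $W=\{p\}$. As $f_1(p)=g_2(p)=1$, it follows that $s=t=C=1$, and both edges at $p$ are coloured $(1,1)$. In every other case $C=0$, and $A+B \geq 0$ by Lemma \ref{lem_meta}(ii). So $A+B-2C$ is non-negative with mean zero, and hence is always zero. Since one of $A$ and $B$ equals $1$, we conclude that for all $f$ and $g$,
\begin{equation}\label{eq_tight}
p,q \in Z, \qquad \text{and} \qquad AB=-1 \ \text{ whenever } p \neq q.
\end{equation}

Let $W=\{p(f): f \in \cF\}$ and $W'=\{q(g): g \in \cG\}$. Let $z \in W$ and $z' \in W'$ be distinct. Applying \eqref{eq_tight} to a fixed $g$ with $q=z'$ shows that $f_2(z)f_1(z')$ is the same for all $f$ with $p=z$. The colourings with $p \neq z$ contribute nothing to $\mu=\E[f_2(z)f_1(z')]$, by swapping the left chain at $z$. Hence $|\mu|=\Pr(p=z)$. The colour permutations $(a,b) \mapsto (b,a)$ and $(a,b) \mapsto (ab,b)$ preserve $\cF$, so that also
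$$\mu=\E[f_1(z)f_2(z')]=\E[f_2(z)f_1(z')f_2(z')].$$
Only colourings with $p=z'$ contribute to the first of these expressions. Write $z \sim z'$ if $z$ and $z'$ are the ends of one left chain. Only colourings with $z \sim z'$ contribute to the second expression. Indeed, the others cancel in pairs, by swapping the left chain at $z$ if $p \neq z$ and the left chain at $z'$ if $p=z$. Therefore
\begin{equation}\label{eq_three}
\Pr(p=z') \geq \Pr(p=z)>0 \qquad \text{and} \qquad \Pr(z \sim z') \geq \Pr(p=z).
\end{equation}

The first inequality gives $W' \subseteq W$. In particular $y \notin W \cup W'$, so the same argument applies with the two sides interchanged. Thus $W=W'$, and \eqref{eq_three} also holds for $q$ and right chains. Now fix $z' \in W$. The event $p=z'$ and the events $z \sim z'$, for $z \in W \setminus \{z'\}$, are disjoint. By \eqref{eq_three}, their probabilities sum to at least $\sum_{z \in W}\Pr(p=z)=1$. So for every $f$, each free left chain with an end in $W$ has both ends in $W$. The same holds for right chains and every $g$.

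By Lemma \ref{lem_meta}(iii), $A=B=1$ for all $f$ and $g$. By \eqref{eq_tight}, $p=q$ for all $f$ and $g$. So $W$ is a single vertex, and both edges at it are always coloured $(1,1)$. This vertex is $4$-tied.
\end{proof}

\begin{lemma}\label{lem_k}
Let $k \geq 4$. Let $(L,R)$ be a light pair such that $L$ and $R$ are $k$-colourable but $L \cup R$ is not. Then some vertex of $Z$ is $k$-tied.
\end{lemma}

\begin{proof}
We use the colours $1,\dots,k$, and consider only colourings in which $e$ is coloured $1$. Let $f$ and $g$ be any such colourings of $L$ and $R$. The edges with colours in $\{1,2,3,4\}$ form a light pair $(L',R')$.

Suppose that $L' \cup R'$ is $4$-colourable. Recolour its edges accordingly, keeping $e$ coloured $1$. No junction is now monochromatic in a colour at most $4$. For $c=5,\dots,k$ in turn, take the edges of $L$ and of $R$ with colours in $\{2,3,4,c\}$, and add one new isolated edge to both graphs. This is a light pair. It has no $4$-tied vertex, because the new edge may receive any colour. By Lemma \ref{lem_four}, the edges taken can be recoloured from $\{2,3,4,c\}$ so that no junction among them is monochromatic. After this step no junction is monochromatic in a colour at most $c$. We end with a $k$-colouring of $L \cup R$, a contradiction.

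By Lemma \ref{lem_four}, therefore, $(L',R')$ has a $4$-tied vertex $z$. Colour $1$ appears at $z$ in both $f$ and $g$. The Kempe chain of $f$ in colours $1,2$ which starts with $e$ must end at $z$. Otherwise swapping it would change the colour of $e$ but not the colour at $z$. So $z=z(f)$ is determined by $f$ alone, and colour $1$ appears at $z(f)$ in every $g$.

It remains to show that $z(f)$ does not depend on $f$. If it does, then colour $1$ appears in every $g$ at two distinct vertices $z,z' \in Z$, where $z' \neq y$. Take any $g$ and a colour $c$ missing at $z$ in $g$. Then $c$ is also missing at $z'$. So the Kempe chain in colours $1,c$ which starts with $e$ contains at most one of $z$ and $z'$. Swapping the chain in these colours at a vertex it misses removes colour $1$ from that vertex, a contradiction.
\end{proof}

\begin{theorem}\label{thm_even}
Let $G$ be a $k$-critical graph with $k \geq 4$. Then $G$ has an even factor.
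\end{theorem}

\begin{proof}
Suppose not, and let $X$ be as in Lemma \ref{lem_barrier}. We select a component of $G-X$ as in \cite{SW}. Each $v \in X$ is adjacent to exactly $d(v)$ components $D$, so
$$\sum_{D}\ \sum_{v \in N(D)}\Big(1-\frac{2}{d(v)}\Big)=\sum_{v \in X}(d(v)-2).$$
By Lemma \ref{lem_barrier}(iii), the inner sum is less than $1$ for some $D$. A vertex of degree three contributes $1/3$ to it, and a vertex of larger degree contributes at least $1/2$. Let $e$ be the edge from $D$ to a vertex of largest degree in $N(D)$, and let $Z$ consist of the other vertices of $N(D)$. Then every vertex of $Z$ is divalent, except for at most one of degree three. Since $G$ is bridgeless and $|N(D)|$ is odd, $|Z| \geq 2$.

Let $L$ be formed by the edges with an end in $D$, and let $R$ be formed by the remaining edges together with $e$. Then $(L,R)$ is a light pair of proper subgraphs of $G$ with union $G$. By Lemma \ref{lem_k}, some $z \in Z$ is $k$-tied.

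Let $e'$ be the edge of $L$ at a vertex of $Z \setminus \{z\}$, and take a $k$-colouring of $G-e'$. It restricts to colourings of $R$ and of $L-e'$. The latter extends to $L$, because $e'$ is pendant in $L$. Hence the colour of $e$ appears on two different edges of $G-e'$ at $z$, a contradiction.
\end{proof}

We turn to $k=3$. The colours $1,2,3$ are now the non-zero elements of $\mathbb{Z}_2^2$, so three colours are distinct exactly when they sum to zero. The \textit{block} $B$ consists of a hexagon $adubcv$, a vertex $z$ adjacent to $u$ and $v$, and five dangling edges. Those at $a,b$ form the \textit{left pair}, those at $c,d$ form the \textit{right pair}, and the one at $z$ is the \textit{spoke}. See Figure \ref{fig_H}. The \textit{value} of a pair is the sum of its two colours. Part (i) of the next lemma is well known \cite{Holyer}.

\begin{lemma}\label{lem_block}
The following statements hold:
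\begin{enumerate}
\item[(i)] An assignment of colours to the dangling edges extends to a $3$-colouring of $B$ if and only if one pair has value zero and the value of the other is the colour of the spoke.
\item[(ii)] For each non-dangling edge $h$, there is a $3$-colouring of $B-h$ in which both values are zero, and one in which both are non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In a $3$-colouring of $B$, summing over the vertices shows that the five dangling edges sum to zero. So the colour of the spoke is the sum of the two values. Join each pair to a new vertex, and join these two vertices and the spoke to a third. The result is the Petersen graph. If both values were non-zero, the colouring would extend to it, which is impossible.

Conversely, the automorphism $(a\,c)(b\,d)$ interchanges the pairs. So we may assume that the dangling edges at $d,c,z$ are coloured $1,2,3$, and that those at $a,b$ share a colour $\alpha$. Colour $zu$ with $1$ and $zv$ with $2$. For $\alpha=1,2,3$, respectively, colour $ad,du,ub,bc,cv,va$ with
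$$(2,3,2,3,1,3), \qquad (3,2,3,1,3,1), \qquad (2,3,2,1,3,1).$$

(ii) Using also the automorphism $(a\,b)(c\,d)(u\,v)$, we may assume that $h \in \{ad,bu,uz\}$. In the colouring with $\alpha=1$, two Kempe chains in colours $1,2$ run from the left pair to the right pair. One passes through $a,d$ and the other through $b,u,z,v,c$. Deleting $h$ cuts one of them in two. Swapping the part which meets the right pair makes both values zero. Swapping the other part instead makes both non-zero.
\end{proof}

We define the graph $H$ as follows. Take blocks $B_i$ for $i \in \mathbb{Z}_8$, with vertices $a_i,b_i,\dots$ and so on.
\begin{itemize}
\item Join consecutive pairs to form the edges $c_ia_{i+1}$ and $d_ib_{i+1}$ for each $i$.
\item Join spokes to form the edges $z_0z_4$, $z_1z_5$ and $z_3z_7$. Discard the spokes at $z_2$ and $z_6$.
\item Subdivide once each of the edges $c_1a_2$, $c_2a_3$, $c_5a_6$, $c_6a_7$, $z_1z_5$ and $z_3z_7$.
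\end{itemize}
Then $H$ is connected, with $62$ vertices and maximum degree three. When colouring $H$, we give a discarded spoke the colour missing at its end.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[font=\small, line width=0.7pt]
\begin{scope}[xshift=-6.3cm]
\coordinate (a) at (150:1.3);
\coordinate (d) at (210:1.3);
\coordinate (u) at (270:1.3);
\coordinate (b) at (330:1.3);
\coordinate (c) at (30:1.3);
\coordinate (v) at (90:1.3);
\draw (a)--(d)--(u)--(b)--(c)--(v)--cycle;
\draw (u)--(v);
\draw (0,0)--(0.65,0);
\foreach \t in {30,150,210,330} {\draw (\t:1.3)--(\t:2.1);}
\node[vx, label=above:$a$] at (a) {};
\node[vx, label=below:$d$] at (d) {};
\node[vx, label=below:$u$] at (u) {};
\node[vx, label=below:$b$] at (b) {};
\node[vx, label=above:$c$] at (c) {};
\node[vx, label=above:$v$] at (v) {};
\node[vx, label=left:$z$] at (0,0) {};
\end{scope}
\draw (0,0) circle (2.55);
\draw (0,0) circle (2.25);
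\draw[line width=2pt] (90:2.4)--(270:2.4);
\draw (45:2.4)--(225:2.4);
\draw (135:2.4)--(315:2.4);
\foreach \t in {22.5,-22.5,157.5,202.5} {\fill (\t:2.55) circle (2.6pt);}
\fill (45:1.1) circle (2.6pt);
\fill (135:1.1) circle (2.6pt);
\foreach \i/\t in {0/90,1/45,2/0,3/315,4/270,5/225,6/180,7/135} {
  \node[circle, draw, fill=white, minimum size=9mm, inner sep=0pt] at (\t:2.4) {$B_{\i}$};
}
\end{tikzpicture}
\caption{The block $B$ and the graph $H$. The outer circle carries the edges $c_ia_{i+1}$ and the inner circle carries the edges $d_ib_{i+1}$. Black dots are subdividing vertices. The thick edge is $z_0z_4$.}
\label{fig_H}
\end{figure}

\begin{lemma}\label{lem_H}
The graph $H$ is $3$-critical, and no 2-factor of $H$ contains $z_0z_4$.
\end{lemma}

\begin{proof}
Given a $3$-colouring of $H$, let $l_i$ and $r_i$ be the values of the left and right pairs of $B_i$, and let $s_i$ be the colour of its spoke. By Lemma \ref{lem_block}(i) and the construction:
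\begin{enumerate}
\item[(H1)] Exactly one of $l_i$ and $r_i$ is zero, and the other equals $s_i$.
\item[(H2)] $r_i=l_{i+1}$ for $i \in \{7,0,3,4\}$, and $r_i \neq l_{i+1}$ for $i \in \{1,2,5,6\}$.
\item[(H3)] $s_0=s_4$, $s_1 \neq s_5$ and $s_3 \neq s_7$.
\end{enumerate}
If $r_0 \neq 0$, then $r_1=0$ and $s_1=s_0$. If $l_0 \neq 0$, then $l_7=0$ and $s_7=s_0$. In the same way, either $r_5=0$ and $s_5=s_4$, or $l_3=0$ and $s_3=s_4$. Two of the four combinations contradict (H3). In the other two, $r_1=l_3=0$ or $r_5=l_7=0$. By (H2), both values of $B_2$ or both values of $B_6$ are then non-zero, contradicting (H1). So $H$ is not $3$-colourable.

We now colour $H-h$ for each edge $h$. The shift $i \mapsto i+4$ is an automorphism of $H$. So is $i \mapsto -i$ combined with $(a\,c)(b\,d)$. We may therefore assume that $h$ has an end in $B_0$, $B_1$ or $B_2$.

Any values $r_i,l_{i+1}$ satisfying (H2) can be realised on the edges between $B_i$ and $B_{i+1}$. Give $d_ib_{i+1}$ any colour $\gamma \notin \{r_i,l_{i+1}\}$, and give the edges leaving the blocks at $c_i$ and $a_{i+1}$ the colours $\gamma+r_i$ and $\gamma+l_{i+1}$. Every block satisfying (H1) can then be coloured, by Lemma \ref{lem_block}(i). We use the following choices of $(l_i,r_i)$, where $\delta$ is a colour and each $*$ is an arbitrary non-zero value.
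$$\begin{array}{c|cccccccc}
 & B_0 & B_1 & B_2 & B_3 & B_4 & B_5 & B_6 & B_7\\ \hline
\text{row } 0 & (0,0) & (0,2) & (0,1) & (0,1) & (1,0) & (0,3) & (0,1) & (2,0)\\
\text{row } 1 & (0,1) & (1,*) & (0,1) & (0,1) & (1,0) & (0,\delta) & (0,1) & (2,0)\\
\text{row } 2 & (0,1) & (1,0) & (*,*) & (0,1) & (1,0) & (0,2) & (0,1) & (2,0)\\
\text{row } 3 & (0,1) & (1,0) & (1,0) & (2,0) & (0,\delta) & (\delta,0) & (1,0) & (3,0)
\end{array}$$
Every row satisfies (H2). In row 3, the only condition to fail is $s_1 \neq s_5$ when $\delta=1$, and $s_0=s_4$ when $\delta=2$. This colours $H-h$ when $h$ is the spoke of $B_1$ or of $B_0$.

For $j \in \{0,1,2\}$, call an assignment of colours to the dangling edges of $B_j$ \textit{exceptional} if both values are zero (for $j=0$) or both are non-zero (for $j=1,2$). We claim that every exceptional assignment extends to all edges outside $B_j$. After permuting colours, we may assume that $s_0=1$ if $j=0$, and that $l_1=1$ if $j=1$. Use row $j$, with $\delta \neq s_1$ if $j=1$. Then (H3) holds, and (H1) holds at every other block. The two colours $\gamma$ next to $B_j$ are prescribed. They are admissible, since each differs from the value of its pair in $B_j$, and the facing value in the next block is either the same or zero. This proves the claim.

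If $h$ lies inside $B_j$, the claim and Lemma \ref{lem_block}(ii) colour $H-h$. Finally, let $h$ belong to a pair of $B_j$. Take a colouring of $B_j$ in which this pair has non-zero value if $j=0$, and value zero otherwise. Changing the colour of $h$ alone gives an exceptional assignment, so the claim again colours $H-h$. Thus $H$ is $3$-critical.

Let $F$ be a 2-factor of $H$. It contains every edge at a divalent vertex. Each of $a_2,u_2,c_2$ has a divalent neighbour, and so meets exactly one edge of $F$ on the hexagon of $B_2$. These are alternate vertices of the hexagon, so $F$ contains exactly three of its edges. Each of $d_2,b_2,v_2$ meets at least one of the three, and hence exactly one. Therefore $F$ contains $d_1b_2$ and $d_2b_3$. By symmetry, it contains $d_5b_6$ and $d_6b_7$.

Seven edges leave $B_7 \cup B_0 \cup B_1$. Four of them, at $a_7$, $c_1$, $z_7$ and $z_1$, lead to divalent vertices. Two more are $d_6b_7$ and $d_1b_2$. These six lie in $F$. Since $F$ meets every edge cut in an even number of edges, it avoids the seventh, which is $z_0z_4$.
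\end{proof}

\begin{theorem}\label{thm_three}
There is a $3$-critical graph of order $131$ with no even factor, and hence with no 2-factor. Moreover, for each $j \geq 1$ there is a $3$-critical graph of order $n=268j+131$ in which every spanning even subgraph has more than $n/134$ isolated vertices.
\end{theorem}

\begin{proof}
Let $P^*$ be obtained from $B$ by discarding the spoke and joining each pair to a new divalent vertex. This is the Petersen graph with a vertex deleted. It is well known to be $3$-critical, as also follows from Lemma \ref{lem_block}. Insert a copy of $H-z_0z_4$ at each of the two new vertices, and call the result $G_0$. It has $7+2 \cdot 62=131$ vertices, and it is $3$-critical by Lemmas \ref{lem_hajos} and \ref{lem_H}.

Suppose that $F$ is an even factor of $G_0$. As the maximum degree is three, $F$ is a 2-factor. Each copy of $H-z_0z_4$ is attached by two edges, and $F$ contains both or neither. If it contained both, replacing them by $z_0z_4$ would give a 2-factor of $H$ forbidden by Lemma \ref{lem_H}. So $F$ contains no edge leaving the seven vertices which remain from $P^*$. In the subgraph they induce, the three neighbours $b,d,z$ of $u$ all have degree two. Hence $u$ has degree three in $F$, a contradiction.

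For the second statement, let $J_1=P^*$. Obtain $J_{j+1}$ from $J_j$ by inserting, at a divalent vertex, a copy of $P^*$ less an edge. Then $J_j$ is $3$-critical and has $8j+1$ vertices, of which $2j+1$ are divalent. Fix an edge $h$ of $G_0$, and insert a copy of $G_0-h$ at each of these $2j+1$ vertices. The result $G_j$ is $3$-critical, of order
$$n=8j+1+130(2j+1)=268j+131.$$
A spanning even subgraph of $G_j$ contains both or neither of the two edges attaching any one copy. Adding $h$ in the former case, it yields a spanning even subgraph of $G_0$ with the same degrees on that copy. So each copy contains an isolated vertex, and there are at least $2j+1>n/134$ of them.
\end{proof}

Three is therefore the only maximum degree for which a critical graph can fail to have an even factor. We have not tried to optimise the constants in Theorem \ref{thm_three}.

\begin{problem}
What is the least $c$ such that every $3$-critical graph of order $n$ has a set of disjoint cycles which misses at most $cn$ vertices?
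\end{problem}

\section*{Acknowledgment}

This manuscript was produced by an AI system. The proofs use no computation and have not been machine-checked. Besides the sources named above, we note that the assignment in the proof of Lemma \ref{lem_meta} is a case of the standard matching argument for satisfying formulas in which each variable occurs few times; see \cite{Tovey}.

\begin{thebibliography}{99}

\bibitem{AK} J. Akiyama and M. Kano, \textit{Factors and Factorizations of Graphs}, Springer, 2011.

\bibitem{Allie2019} I. Allie, Oddness to resistance ratios in cubic graphs, \textit{Discrete Math.} 342 (2019), 387--392.

\bibitem{Allie2026} I. Allie, Weak oddness to resistance ratios in snarks, arXiv preprint, November 2026.

\bibitem{BS} S. Bej and E. Steffen, Factors of edge-chromatic critical graphs: a brief survey and some equivalences, \textit{Lecture Notes of Seminario Interdisciplinare di Matematica} 14 (2017), 37--48.

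\bibitem{CFS} G. Chen, F. Folz and S. Shan, A sharp form of the Overfull Conjecture, arXiv:2611.32763, 2026.

\bibitem{ChenShan} G. Chen and S. Shan, Vizing's 2-factor conjecture involving large maximum degree, \textit{J. Graph Theory} 86 (2017), 422--438.

\bibitem{LeChenShan} L. Chen and S. Shan, A characterization of edge-chromatic 3-critical graphs, arXiv:2606.27131, 2026.

\bibitem{Fleischner} H. Fleischner, Spanning eulerian subgraphs, the splitting lemma, and Petersen's theorem, \textit{Discrete Math.} 101 (1992), 33--37.

\bibitem{Goldberg} M. K. Goldberg, Construction of class 2 graphs with maximum vertex degree 3, \textit{J. Combin. Theory Ser. B} 31 (1981), 282--291.

\bibitem{GS} S. Gr\"unewald and E. Steffen, Independent sets and 2-factors in edge-chromatic-critical graphs, \textit{J. Graph Theory} 45 (2004), 113--118.

\bibitem{Holyer} I. Holyer, The NP-completeness of edge-coloring, \textit{SIAM J. Comput.} 10 (1981), 718--720.

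\bibitem{Isaacs} R. Isaacs, Loupekhine's snarks: a bifamily of non-Tait-colorable graphs, Technical Report 263, Johns Hopkins University, 1976.

\bibitem{Jakobsen} I. T. Jakobsen, Some remarks on the chromatic index of a graph, \textit{Arch. Math.} 24 (1973), 440--448.

\bibitem{KS} A. Klopp and E. Steffen, Fractional matchings, component-factors and edge-chromatic critical graphs, \textit{Graphs Combin.} 37 (2021), 559--580.

\bibitem{SW} E. Steffen and I. H. Wolf, Even factors in edge-chromatic-critical graphs with a small number of divalent vertices, \textit{Graphs Combin.} 38 (2022); arXiv:2109.11447.

\bibitem{Tovey} C. A. Tovey, A simplified NP-complete satisfiability problem, \textit{Discrete Appl. Math.} 8 (1984), 85--89.

\bibitem{Vizing} V. G. Vizing, The chromatic class of a multigraph, \textit{Kibernetika (Kiev)} 3 (1965), 29--39.

\end{thebibliography}

\end{document}
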